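# Compact Kähler spaces which do not embed in a complex manifold

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

The subject of this paper is the embedding problem for complex spaces: is every compact complex space isomorphic to a closed subspace of a complex manifold? The ambient manifold may have any finite dimension, and it need not be compact or Kähler.

Such an embedding exists locally, by definition. It exists globally for projective spaces, hence for compact curves, and for reduced Stein spaces of bounded embedding dimension ([N]). There are complete varieties which do not embed in a smooth *scheme* ([H]). The obstruction in that case comes from the divisors of the ambient scheme, and a complex manifold need not have any divisors. To our knowledge, no counterexample in the analytic category has appeared.

We show that the answer is negative in every dimension $n\geq 3$, even for Kähler spaces with very mild singularities. There are two independent constructions.

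The first gives a normal compact Kähler space $Z$ with a single singular point, of type $\mathbb C^n/\pm1$. Every holomorphic map from $Z$ to a complex manifold is constant. For $n\geq4$, so is every holomorphic map from $Z$ to a local complete intersection (Theorem 2.2). These spaces occur as arbitrarily small locally trivial deformations of projective varieties (Corollary 2.1).

The second shows that local complete intersections themselves need not embed. It gives a compact Kähler threefold with simple normal crossings which has no finite holomorphic map to a complex manifold (Theorem 2.4). We do not settle the problem in dimension two.

The closest earlier work is due to Voisin ([Vo]), who used the theorem of Bando and Siu to find coherent sheaves on complex tori without locally free resolutions, and to Verbitsky ([V2]), who described the coherent sheaves on a generic torus. Our first construction depends on their results, which we recall as Theorem 3.1. The second uses the rotation $(3+4i)/5$, which has infinite order and takes a lattice to a commensurable one. Gluing tori along this rotation is an idea of Leary and Minasyan ([LM]), who applied it in geometric group theory.

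**Contents.**

1. Complex spaces and complex tori.
2. Spaces which cannot be embedded.
3. Coherent sheaves over tori without divisors.

Section 1 contains the definitions and constructs the tori we need. Section 2 describes both examples and derives their properties from two statements about sheaves, Theorems 2.1 and 2.3. These two statements are proven in Section 3.

## 1. Complex spaces and complex tori.

**Definition 1.1:** A reduced complex space is **Kähler** if it has an open cover with functions $\varphi_\alpha$, one on each set of the cover, such that:

(i) each $\varphi_\alpha$ is the restriction of a smooth strictly plurisubharmonic function under a local embedding in $\mathbb C^N$;

(ii) each difference $\varphi_\alpha-\varphi_\beta$ is locally the real part of a holomorphic function.

The quotient of a compact Kähler manifold by a finite group is a normal Kähler space ([Var]).

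A complex space has **simple normal crossings** if its irreducible components are smooth and it is locally isomorphic to a union of coordinate hyperplanes. We write $\Omega_Y$ for the sheaf of Kähler differentials of a complex space $Y$.

**Definition 1.2:** A coherent sheaf $Ob$ on $Y$ is called an **obstruction sheaf** if every point has a neighbourhood with a morphism $\phi:\mathcal O^a\to\mathcal O^b$ such that, on this neighbourhood,
$$\operatorname{coker}\phi\cong\Omega_Y,\qquad \operatorname{coker}\phi^t\cong Ob .$$

**Proposition 1.1:** Every local complete intersection has an obstruction sheaf. So does every complex space with a perfect obstruction theory in the sense of [BF].

**Proof:** Let $Y$ be defined locally in $\mathbb C^b$ by a regular sequence of length $a$, and let $\phi$ be its Jacobian matrix. Then $\operatorname{coker}\phi=\Omega_Y$. The sheaf $\operatorname{coker}\phi^t$ is the first tangent cohomology sheaf $\mathcal T^1_Y$, which is defined globally ([P]).

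A perfect obstruction theory is a complex $E$ with $\mathcal H^0(E)\cong\Omega_Y$ which is locally represented by $\mathcal O^a\to\mathcal O^b$ in degrees $-1,0$. In this case we take $Ob=\mathcal H^1(E^\vee)$. ∎

**Definition 1.3:** A compact complex torus $T$ of dimension $n$ is called **generic** if
$$H^{p,p}(T)\cap H^{2p}(T,\mathbb Q)=0\quad\text{for }0<p<n .$$

The class of a subvariety of a compact Kähler manifold is a non-zero Hodge class. Therefore every proper closed analytic subset of a generic torus is finite. In particular, every coherent sheaf on it is locally free outside a finite set.

**Proposition 1.2:** The linear complex structures on $\mathbb R^{2n}$ for which $\mathbb R^{2n}/\mathbb Z^{2n}$ is generic form a dense set.

**Proof:** Let $\alpha$ be a non-zero rational constant $2p$-form, $0<p<n$. It has type $(p,p)$ for a complex structure $J$ exactly when it is annihilated by $J\in\mathfrak{sl}(2n,\mathbb R)$.

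Suppose this holds on a non-empty open set of complex structures. By analyticity it holds on a connected component. The linear span of that component is invariant under conjugation by $SL(2n,\mathbb R)$, so it is all of $\mathfrak{sl}(2n,\mathbb R)$. This algebra has no non-zero invariant $2p$-forms, a contradiction. Hence each $\alpha$ excludes a closed nowhere dense set, and Baire's theorem applies. ∎

The second construction needs a torus with many isogenies and no curves. Let $\mathbb H$ be the quaternions with the standard scalar product, and let
$$\Lambda=\mathbb Z\oplus\mathbb Zi\oplus\mathbb Zj\oplus\mathbb Zk .$$
For an imaginary quaternion $L$, put $\omega_L(x,y)=\langle Lx,y\rangle$. If $|L|=1$, left multiplication by $L$ is a complex structure on $\mathbb H/\Lambda$, with Kähler form $\omega_L$.

**Proposition 1.3:** There is a two-dimensional complex torus $A$ with a flat Kähler form $\omega$ and an action $\lambda\mapsto[\lambda]$ of the ring $\mathbb Z[i]$ by endomorphisms, such that:

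(i) $A$ contains no compact curves;

(ii) for $\lambda\neq0$, the map $[\lambda]$ is an isogeny of degree $|\lambda|^4$, and $[\lambda]^*\omega=|\lambda|^2\omega$.

**Proof:** Let $[\lambda]$ be right multiplication by $\lambda$ on $\mathbb H/\Lambda$. It commutes with every $L$ and multiplies the scalar product by $|\lambda|^2$. This gives (ii) for every choice of $L$.

Property (i) holds for all but countably many $L$. This is a special case of [V1], Proposition 2.2 and Theorem 2.2, and it can be checked directly. Let $C$ be a curve for the complex structure $L$. The linear functional $L'\mapsto\int_C\omega_{L'}$ is positive at $L$. It vanishes on $L^\perp$, because the corresponding forms have type $(2,0)+(0,2)$. Hence $L$ is determined by the homology class of $C$, and there are only countably many such classes. ∎

A torus isogenous to a torus without curves also has no curves. We now define an invariant of sheaves on such tori.

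Let $B$ be a two-dimensional torus without curves. Let $\mathcal C(B)$ be the quotient of the category of coherent sheaves on $B$ by the subcategory of sheaves with finite support. Every torsion sheaf on $B$ has finite support, so every non-zero object of $\mathcal C(B)$ has positive rank. Thus a sheaf $F$ has length at most $\operatorname{rk}F$ in $\mathcal C(B)$, and the Jordan–Hölder theorem applies. We call the Jordan–Hölder factors of $F$ in $\mathcal C(B)$ its **factors**.

Line bundles are simple objects of $\mathcal C(B)$. Two line bundles which are isomorphic in $\mathcal C(B)$ are isomorphic as sheaves. Indeed, a morphism whose kernel and cokernel have finite support induces an isomorphism of double duals.

Put $P(B)=\operatorname{Pic}^0(B)\otimes_{\mathbb Z}\mathbb Q$. The class $[M]\in P(B)$ of a line bundle $M\in\operatorname{Pic}^0(B)$ vanishes exactly when $M$ is torsion. An isogeny $\rho:B'\to B$ induces an isomorphism $\rho^*:P(B)\to P(B')$.

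**Definition 1.4:** The **spectrum** $S(F)\subset P(B)$ of a coherent sheaf $F$ consists of all $\ell$ with the following property: for some isogeny $\rho:B'\to B$, one of the factors of $\rho^*F$ is a line bundle $M\in\operatorname{Pic}^0(B')$ with $[M]=\rho^*\ell$.

**Proposition 1.4:** Let $F$ be a vector bundle on $B$.

(i) The set $S(F)$ has at most $\operatorname{rk}F$ elements.

(ii) For every isogeny $\pi:B'\to B$, we have $S(\pi^*F)=\pi^*S(F)$.

(iii) If $M\in\operatorname{Pic}^0(B)$ has a non-zero morphism to $F$, then $[M]\in S(F)$.

**Proof:** Pull-back by an isogeny is exact and preserves finite support. So if a line bundle is a factor of a sheaf, its pull-back is a factor of the pull-back of that sheaf. The isogeny $\rho$ in Definition 1.4 can therefore be replaced by any isogeny which factors through it. Given finitely many isogenies onto $B$, multiplication by a suitable integer factors through all of them.

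It follows that $m$ distinct elements of $S(F)$ give $m$ non-isomorphic factors of a single sheaf $\rho^*F$. This proves (i). It also follows that in Definition 1.4 one may use only the isogenies which factor through $\pi$. This proves (ii). In (iii) the morphism is injective, so $M$ is a factor of $F$. ∎

## 2. Spaces which cannot be embedded.

Let $T$ be a torus and $U\subset T$ the complement of a finite set. A sheaf on $U$ is called **extendable** if it is the restriction of a coherent sheaf on $T$.

**Theorem 2.1:** Assume that $T$ is generic, of dimension $n\geq3$.

(i) An extendable sheaf which has depth at least $2$ at every point of $U$ is locally free.

(ii) Every morphism between extendable vector bundles on $U$ has constant rank.

The proof is given in Section 3.

**Definition 2.1:** Let $T$ be a torus of dimension $n\geq3$, and let $T'$ be its blow-up at all points of order exactly two. We put $Z(T)=T'/\pm1$.

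Along the exceptional divisors, the involution acts as a reflection. Its only other fixed point is $0$. Hence $Z(T)$ is a normal compact Kähler space with exactly one singular point. This point is the terminal quotient singularity $\mathbb C^n/\pm1$.

**Theorem 2.2:** Let $T$ be a generic torus of dimension $n\geq3$, and let $f:Z(T)\to Y$ be a holomorphic map. Assume that either

(a) $Y$ is a complex manifold, or

(b) $n\geq4$ and $Y$ has an obstruction sheaf.

Then $f$ is constant.

**Proof:** Let $h:T'\to Y$ be the composition of $f$ with the quotient map. Let $U\subset T$ be the complement of the centres of the blow-up. We also regard $U$ as an open subset of $T'$. Note that $0\in U$. The restriction to $U$ of a coherent sheaf on $T'$ is extendable, by Grauert's direct image theorem.

We first show that $F=h^*\Omega_Y|_U$ is locally free. In case (a) this is clear. In case (b), consider the extendable sheaves
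$$K=\mathcal Hom(F,\mathcal O_U),\qquad C=h^*Ob|_U .$$
Pull-back is right exact, so Definition 1.2 gives, locally on $U$, exact sequences
$$\mathcal O^a\xrightarrow{\ h^*\phi\ }\mathcal O^b\to F\to0,$$
$$0\to K\to\mathcal O^b\xrightarrow{\ h^*\phi^t\ }\mathcal O^a\to C\to0 .$$

The sheaf $K$ is reflexive, so it is locally free by Theorem 2.1 (i). Then $C$ has projective dimension at most $2$. By the Auslander–Buchsbaum formula, its depth is at least $n-2\geq2$. Theorem 2.1 (i) now shows that $C$ is locally free. Therefore the matrix $h^*\phi^t$ has locally constant rank. The same is true of $h^*\phi$, and $F$ is locally free.

By Theorem 2.1 (ii), the differential
$$dh:F\to\Omega_U$$
has constant rank. Its image near $0$ is generated by the forms $d(u\circ h)$, where $u$ is a holomorphic function on $Y$ near $h(0)$. Each $u\circ h$ is an even function, so its differential vanishes at $0$. Thus $dh$ has rank zero at $0$, and hence everywhere on $U$. Since $U$ is connected and dense in $T'$, the map $h$ is constant. ∎

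In particular, $Z(T)$ is not a subspace of a complex manifold. For $n\geq4$, Proposition 1.1 shows that it is not a subspace of a local complete intersection. Taking $f$ to be the identity, we also see that for $n\geq4$ it carries no perfect obstruction theory.

**Corollary 2.1:** Let $T_0$ be an abelian variety of dimension at least $3$. The projective variety $Z(T_0)$ has arbitrarily small locally trivial deformations which admit no non-constant holomorphic map to a complex manifold.

**Proof:** Apply Definition 2.1 to the universal deformation of $T_0$, blowing up the sections of order two. The resulting family is locally trivial. By Proposition 1.2, the generic tori are dense in its base, and Theorem 2.2 applies to them. ∎

We turn to spaces with normal crossings. Here the role of Theorem 2.1 is played by the following statement, which is also proven in Section 3.

**Theorem 2.3:** Let $B$ be a two-dimensional torus without curves, and let $V$ be a vector bundle on $B\times\mathbb P^1$. The spectrum of $V_t=V|_{B\times\{t\}}$ does not depend on $t\in\mathbb P^1$.

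Let $\pi:B\to B'$ be an isogeny of degree $5$ between two-dimensional tori without curves. Choose a generator $\gamma$ of its kernel and a primitive fifth root of unity $\zeta$. The automorphism
$$(b,t)\mapsto(b+\gamma,\zeta t)$$
generates a free action of $\mathbb Z/5$ on $B\times\mathbb P^1$. We denote the quotient, a smooth compact threefold, by $Y(\pi)$.

For $t=0,1,2$, let $D_t(\pi)\subset Y(\pi)$ be the image of $B\times\{t\}$. These are three disjoint smooth divisors. The quotient map identifies $D_1(\pi)$ and $D_2(\pi)$ with $B$. It identifies $D_0(\pi)$ with $B'$, and the map $B\times\{0\}\to D_0(\pi)$ is then $\pi$.

Let $V$ be a vector bundle on $Y(\pi)$. Applying Theorem 2.3 to its pull-back to $B\times\mathbb P^1$, and using Proposition 1.4 (ii), we obtain
$$S(V|_{D_1(\pi)})=S(V|_{D_2(\pi)})=\pi^*S(V|_{D_0(\pi)}).\tag{2.1}$$

Now take the torus $A=\mathbb H/\Lambda$ of Proposition 1.3. The isogenies $[2+i]$ and $[2-i]$ have degree $25$. Choosing a subgroup of order $5$ in each kernel, we factor them as
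$$[2\pm i]:\quad A\xrightarrow{\ \pi_\pm\ }B_\pm\xrightarrow{\ \rho_\pm\ }A,$$
where $\pi_\pm$ and $\rho_\pm$ have degree $5$.

Choose also a character $\chi:\Lambda\to U(1)$ of infinite order, and put
$$W=(\mathbb H\times\mathbb P^1)/\Lambda,\qquad \lambda\cdot(x,t)=(x+\lambda,\chi(\lambda)t).$$
This is a $\mathbb P^1$-bundle over $A$. Let $\Sigma\cong A$ be its section $t=0$. The normal bundle $M$ of $\Sigma$ is a non-torsion element of $\operatorname{Pic}^0(A)$. If $T_{W/A}$ denotes the relative tangent bundle, then
$$T_{W/A}|_\Sigma\cong\mathcal O_W(\Sigma)|_\Sigma\cong M.\tag{2.2}$$

**Definition 2.2:** Let $X$ be the space obtained from the five threefolds $Y(\pi_+)$, $Y(\rho_+)$, $Y(\pi_-)$, $Y(\rho_-)$ and $W$ by gluing the following pairs of divisors. Each pair is glued by the identity map of the indicated torus.

| First divisor | Second divisor | Torus |
|---|---|---|
| $D_1(\pi_+)$ | $D_1(\pi_-)$ | $A$ |
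| $D_0(\pi_+)$ | $D_1(\rho_+)$ | $B_+$ |
| $D_0(\pi_-)$ | $D_1(\rho_-)$ | $B_-$ |
| $D_0(\rho_+)$ | $D_0(\rho_-)$ | $A$ |
| $D_2(\pi_+)$ | $\Sigma$ | $A$ |

A local holomorphic function on $X$ is a collection of holomorphic functions on the five threefolds which agree on the glued divisors.

The first four components form a cycle, and $W$ is attached to one of them.

**Proposition 2.1:** The space $X$ is a connected compact Kähler threefold with simple normal crossings and no triple points.

**Proof:** Each component is locally the product of an open subset of a torus and $\mathbb P^1$. The divisors used for gluing are given by $t=\mathrm{const}$, and they are disjoint within each component. Near a double point, therefore,
$$X\cong\Delta\times\{(s,s')\mid ss'=0\},$$
where $\Delta$ is a ball in the common torus, and $s,s'$ are local coordinates on the two copies of $\mathbb P^1$. It remains to prove that $X$ is Kähler.

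Give $D_0(\rho_\pm)$ the form $\omega$, and give $B_\pm$ the form $\rho_\pm^*\omega$. Give $D_1(\pi_\pm)$, $D_2(\pi_+)$ and $\Sigma$ the form $5\omega$. These choices are compatible with all four isogenies, because
$$[2+i]^*\omega=[2-i]^*\omega=5\omega .$$
On each component, take the sum of the corresponding flat form and the Fubini–Study form of $\mathbb P^1$. This sum is well defined, since $\zeta$ and $\chi$ are unitary. We get Kähler forms on the five components which agree on the glued divisors.

At a smooth point of $X$, take a local potential of this form. At a double point, take
$$\varphi(x)+\psi(s)+\psi'(s'),$$
where $\varphi$ is a potential of the flat form on $\Delta$, and $\psi,\psi'$ are potentials of the two Fubini–Study forms. This function is strictly plurisubharmonic in the ambient coordinates $(x,s,s')$. On each branch it is a potential of the chosen Kähler form.

The difference of two such potentials is continuous, and it is pluriharmonic on each branch. Locally, write it as $\operatorname{Re}g$ on one branch and $\operatorname{Re}g'$ on the other, with $g,g'$ holomorphic. On the double locus, $g-g'$ is an imaginary constant. After adjusting $g'$ by this constant, the two functions define a holomorphic function on $X$. This verifies Definition 1.1. ∎

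**Theorem 2.4:** Every holomorphic map from $X$ to a complex manifold is constant on each fibre of $W\to A$. In particular, $X$ has no finite holomorphic map to a complex manifold, and it does not embed in one.

**Proof:** We prove the following statement.

$(*)$ *For every vector bundle $V$ on $X$, every morphism $T_{W/A}\to V|_W$ is zero.*

Let $S\subset P(A)$ be the spectrum of the restriction of $V$ to $D_0(\rho_+)=D_0(\rho_-)$. We compute the spectrum of $V$ on $D_1(\pi_+)=D_1(\pi_-)$ along each half of the cycle, applying (2.1) twice in each case. This gives
$$[2+i]^*S=[2-i]^*S.\tag{2.3}$$

The group $\operatorname{Pic}^0(A)$ is the group of unitary characters of $\Lambda$. Hence $\lambda\mapsto[\lambda]^*$ is an action of the ring $\mathbb Z[i]$ on it, and $P(A)$ is a vector space over $\mathbb Q(i)$. By (2.3), the set $S$ is invariant under multiplication by
$$u=\frac{2+i}{2-i}=\frac{3+4i}{5}.$$
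The roots of unity in $\mathbb Q(i)$ are $\pm1$ and $\pm i$, so $u$ has infinite order. Every non-zero vector of $P(A)$ thus has an infinite orbit under $u$. Since $S$ is finite by Proposition 1.4 (i), we have $S\subset\{0\}$.

The section $\Sigma$ is glued to $D_2(\pi_+)$. Using (2.1) again, we find
$$S(V|_\Sigma)=[2+i]^*S\subset\{0\}.\tag{2.4}$$

Suppose that $\sigma:T_{W/A}\to V|_W$ is non-zero. Since $W$ is connected, $\sigma$ vanishes along $\Sigma$ to some finite order $m\geq0$. It therefore defines a morphism $T_{W/A}(m\Sigma)\to V|_W$ whose restriction to $\Sigma$ is non-zero. By (2.2), this restriction is a morphism
$$M^{\otimes(m+1)}\to V|_\Sigma .$$
By Proposition 1.4 (iii), the class $(m+1)[M]$ belongs to $S(V|_\Sigma)$. This class is non-zero, because $M$ is not torsion. This contradicts (2.4) and proves $(*)$.

Finally, let $f:X\to N$ be a holomorphic map to a manifold. Apply $(*)$ to $V=f^*TN$ and to the restriction of $d(f|_W)$ to $T_{W/A}$. This restriction vanishes, so $f$ is constant on the fibres of $W\to A$. ∎

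**Corollary 2.2:** For every $n\geq3$, there is a compact Kähler space of dimension $n$ with simple normal crossings which does not embed in a complex manifold, and whose sheaf of differentials is not a quotient of a vector bundle.

**Proof:** A surjection from a vector bundle $E$ onto $\Omega_X$ would induce a surjection $E|_W\to\Omega_{W/A}$. Its dual contradicts $(*)$. This settles $n=3$.

In general, take $X\times\mathbb P^{n-3}$. An embedding of this space in a manifold would restrict to an embedding of $X$. Likewise, a surjection from a vector bundle onto its sheaf of differentials would induce one onto $\Omega_X$. ∎

## 3. Coherent sheaves over tori without divisors.

We use the following result of Bando and Siu ([BS], Corollary 3). Let $F$ be a slope stable reflexive sheaf of rank $r$ on a compact Kähler manifold of dimension $n$ with Kähler form $\eta$. If
$$\big(2r\,c_2(F)-(r-1)c_1(F)^2\big)\cdot[\eta]^{n-2}=0,$$
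then $F$ is locally free.

The next theorem is known. We include its short proof for completeness.

**Theorem 3.1** ([Vo], [V2]): Every reflexive coherent sheaf on a generic torus of dimension $n\geq3$ is locally free.

**Proof:** We use induction on the rank $r$ of the reflexive sheaf $F$. The classes $c_1(F)$ and $c_2(F)$ are rational Hodge classes. They vanish because the torus is generic and $n\geq3$. If $F$ has no saturated subsheaf of rank strictly between $0$ and $r$, then $F$ is stable, and the theorem of Bando and Siu applies.

Otherwise, there is an exact sequence
$$0\to F'\to F\to Q\to0,$$
with $F'$ reflexive and $Q$ torsion-free, both of smaller rank. By induction, $F'$ and $Q^{\vee\vee}$ are locally free. Moreover, $Q=Q^{\vee\vee}$ outside a finite set.

Let $\Delta$ be a small ball centred at a point $x$. On $\Delta\setminus\{x\}$, the sheaf $F$ is an extension of a free sheaf by a free sheaf. Since $n\geq3$, we have $H^1(\Delta\setminus\{x\},\mathcal O)=0$, and the extension splits. A reflexive sheaf on $\Delta$ is the direct image of its restriction to $\Delta\setminus\{x\}$. Hence $F$ is free on $\Delta$. ∎

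**Proof of Theorem 2.1:** (i) Let $F=\bar F|_U$, where $\bar F$ is coherent on $T$. The morphism $F\to F^{\vee\vee}$ is an isomorphism outside a finite set. Both sheaves have depth at least $2$ at the points of this set, so the morphism is an isomorphism everywhere. Thus $F=\bar F^{\vee\vee}|_U$, and this sheaf is locally free by Theorem 3.1.

(ii) Let $\alpha:E_1\to E_2$ be a morphism of extendable vector bundles. By Theorem 3.1, the double duals of their extensions are vector bundles on $T$. By Hartogs' theorem, $\alpha$ extends to a morphism between these bundles. Therefore the kernel, image and cokernel of $\alpha$ are extendable.

The kernel is reflexive, hence locally free by (i). Then $\operatorname{im}\alpha=E_1/\ker\alpha$ has projective dimension at most $1$. Its depth is at least $n-1\geq2$, so it is locally free by (i). The same argument now applies to $\operatorname{coker}\alpha=E_2/\operatorname{im}\alpha$. Since the cokernel is locally free and $U$ is connected, $\alpha$ has constant rank. ∎

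**Proof of Theorem 2.3:** Let $p:B\times\mathbb P^1\to B$ be the projection. For each $t\in\mathbb P^1$, there is an exact sequence
$$0\to V(-1)\to V\to V_t\to0,$$
where $V(-1)$ is the twist of $V$ by $\mathcal O_{\mathbb P^1}(-1)$. Taking direct images, we get an exact sequence of coherent sheaves on $B$:
$$0\to p_*V(-1)\to p_*V\to V_t\to R^1p_*V(-1)\to R^1p_*V\to0 .$$

The morphisms in this sequence depend on $t$, but the four sheaves other than $V_t$ do not. The multiplicity of a simple object of $\mathcal C(B)$ as a factor is additive in exact sequences. Hence the factors of $V_t$ do not depend on $t$.

For any isogeny $\rho:B'\to B$, apply this argument to the bundle $(\rho\times\mathrm{id})^*V$ on $B'\times\mathbb P^1$. It shows that the factors of $\rho^*V_t$ do not depend on $t$. By Definition 1.4, neither does $S(V_t)$. ∎
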